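# The double ramification cycle of a degenerating abelian variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Holmes extended the double ramification cycle by resolving the Abel–Jacobi section of the universal Jacobian. We carry out this construction for any section of any semistably degenerating family of principally polarized abelian varieties, and we prove a finite closed formula for the resulting class. Such formulas were known for Jacobians and for degenerations of torus rank at most one. As consequences we prove, over $\mathbb C$, a conjecture of Canning–Molcho–Oprea–Pandharipande on $\lambda_g$ and a conjecture of Bae–Feusi–Iribar López–Molcho on the zero section.

## 1. Introduction

We work over $\mathbb C$, and Chow groups have rational coefficients. A *pair* $(S,D)$ is a connected smooth proper Deligne–Mumford stack with a normal crossings divisor. Put $U=S\setminus D$. A morphism of pairs $f:(S',D')\to(S,D)$ is a morphism with $f^{-1}(D)\subset D'$.

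Let $G\to S$ be a semiabelian scheme with zero section $0_G$, such that $A=G|_U$ is a principally polarized abelian scheme of dimension $g\ge1$. Let $\lambda_i$ be the Chern classes of its Hodge bundle $\mathbb E$. Fix $\sigma\in A(U)$.

Following [H], let $S^\circ$ be the largest open substack on which $\sigma$ extends to a section of $G$, and put $Z=\sigma^{-1}(0_G)\subset S^\circ$. If $Z$ is closed in $S$, the class $\sigma^![0_G]$ on $Z$ pushes forward to
$$\mathrm{DR}(\sigma)\in \mathrm{CH}^g(S).$$

### 1.1 Previous results

**Jacobians.** For the Abel–Jacobi section over $\overline{\mathcal M}_{g,N}$, Holmes [H] proved that $Z$ is proper on all sufficiently fine modifications and that the resulting classes stabilize. Pixton's formula for the limit was proved in [JPPZ] in the untwisted case and in [BHPSS] in general. The associated relations in degree above $g$ are due to [CJ, BHPSS]. The class on the modification itself, the logarithmic double ramification cycle, was computed in [HMPPS] using a choice of stability condition. A second proof is in [CH], and a K-theoretic version is in [A+].

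**General abelian varieties.** Let $\theta\in\mathrm{CH}^1(A)$ be the symmetric class of the polarization, trivialized along zero. Over $U$ the zero section has class $\theta^g/g!$, by the Fourier theory of [DM]. Over the boundary, formulas are known in torus rank at most one. The case $\sigma=0$ is due to Ekedahl–van der Geer [EG]. The general case is due to Bae–Feusi–Iribar López–Molcho [BFIM], following [GZ, BMP].

In arbitrary torus rank, even the shape of the answer was conjectural; see [CMOP, Conjecture D] and [BFIM, Conjecture 2]. To my knowledge no formula was known.

### 1.2 The new result

Write $Q[k]=k^tQk$ and $\mathbf e(x)=\exp(2\pi i x)$. Around a point of $S$, take an étale polydisc $\Delta$ on which $D=\{t_1\cdots t_r=0\}$. As recalled in §3, one can write $A=\mathbb C^g/(\mathbb Z^g+\tau\mathbb Z^g)$ and lift $\sigma$ to $\zeta\in \mathbb C^g$ so that
$$\tau=\sum_i Q_i\frac{\log t_i}{2\pi i}+\tau_0(t),\qquad \zeta=\sum_i z_i\frac{\log t_i}{2\pi i}+\zeta_0(t).\tag{1}$$
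Here $\tau_0,\zeta_0$ are holomorphic on $\Delta$, the $Q_i$ are integral positive semidefinite matrices, and $z_i\in\mathbb Z^g\cap\operatorname{im}_{\mathbb R} Q_i$. We call such data a *chart*.

For $x\in C=\mathbb R_{\ge0}^r$ put $Q=\sum x_iQ_i$ and $z=\sum x_iz_i$. Let $\varphi:\mathbb R^g\to\mathbb R$ be the lower convex envelope of the function $k\mapsto Q[k]/2$ on $\mathbb Z^g$. Its domains of linearity are the Delaunay cells of $Q$. For $n\geq1$, $p\in\mathbb R^g$ and $m\in\mathbb Z^g$ define
$$\begin{aligned}
\nu&=\min_{k\in\mathbb Z^g}\big(\tfrac12Q[k]+z\cdot k\big),\\
\Phi_n(p)&=\min\{(n-1)\varphi(a)+\varphi(b)+z\cdot b\ :\ a,b\in\mathbb R^g,\ (n-1)a+b=p\},\\
\beta_n(m)&=n\Phi_n(m)-\tfrac12Q[m]-z\cdot m-(n-1)\nu .
\end{aligned}$$
These are functions of $x$, and we write $\Phi_n(x;p)$ when we need to show this.

**Definition.** The pair $(S,D)$ is *adapted* if, in every chart, $\nu$ and all the $\Phi_2(p)$ are linear functions on $C$.

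Suppose $S$ is adapted. We will see that each $\beta_n(m)$ is linear on $C$ and depends only on $m \bmod n$, and that the power sums $\sum_{m \bmod n}\beta_n(m)^j$ are independent of the chart. They are therefore piecewise polynomials on $(S,D)$.

Piecewise polynomials map to $\mathrm{CH}^*(S)$ by a ring homomorphism that is compatible with morphisms of pairs [MPS, HS]. It sends the linear function with values $a_i$ on the rays to $\sum a_iD_i$. The class $\sigma^*\theta$ also has a canonical extension $\vartheta\in\mathrm{CH}^1(S)$, defined in §3. Expanding binomially, we obtain classes
$$F_d(n)=\frac1{n^g}\sum_{m\in(\mathbb Z/n)^g}\frac{(\vartheta+\beta_n(m))^d}{d!}\in\mathrm{CH}^d(S).$$

**Theorem 1.**

(a) *Every $(S,D)$ has an adapted logarithmic modification. If $S$ is adapted, then $Z$ is closed. In that case, for every morphism of pairs $f:S'\to S$, the pair $S'$ is adapted and $\mathrm{DR}(f^*\sigma)=f^*\mathrm{DR}(\sigma)$.*

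(b) *Let $S$ be adapted. For every $d\geq 0$, the function $n\mapsto n^{g-d}F_d(n)$ on the positive integers is a polynomial of degree at most $g+d$. Its constant term is $0$ for $d<g$ and $\mathrm{DR}(\sigma)$ for $d=g$. In particular,*
$$\boxed{\ \mathrm{DR}(\sigma)=\sum_{n=1}^{2g+1}\frac{(-1)^{n-1}}{n^g}\binom{2g+1}{n}\sum_{m\in(\mathbb Z/n)^g}\frac{(\vartheta+\beta_n(m))^g}{g!}\ }\tag{2}$$
*and for $d>g$ the class $F_d(n)$ is a polynomial in $n$ divisible by $n^{d-g}$.*

Part (a) extends Theorems 1.1 and 1.2 of [H] beyond Jacobians, with an explicit criterion for stabilization. The main new result is (b). For the Abel–Jacobi section it computes the logarithmic double ramification cycle without a stability condition, and its pushforward is Holmes's class. Unlike [H], we do not treat integral coefficients or positive characteristic.

**Corollary 2** ([CMOP, Conjecture D]). *On every smooth toroidal compactification of $\mathcal A_g$ refining the second Voronoi compactification, $\lambda_g$ is the class of the $\mathrm{GL}_g(\mathbb Z)$-invariant piecewise polynomial*
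$$Q\longmapsto\frac{(-1)^g}{g!}\sum_{n=1}^{2g+1}\frac{(-1)^{n-1}}{n^g}\binom{2g+1}{n}\sum_{m\in(\mathbb Z/n)^g}\Big(n^2\varphi(m/n)-\tfrac12Q[m]\Big)^g .$$

**Corollary 3** ([BFIM, Conjecture 2]). *Let $\overline{\mathcal X}_g\to\overline{\mathcal A}_g$ be a smooth toroidal compactification of the universal abelian variety, and let $\bar\theta$ be any extension of $\theta$. The class of the closure of the zero section lies in the subring generated by $\bar\theta$ and the piecewise polynomials. The same holds on every open substack.*

### 1.3 Method

We extend a theta line bundle and its translate by $\sigma$ to line bundles $L_0,L_1$ on a proper model $\pi:X\to S$, and study
$$V_n=R\pi_*(L_0^{\,n-1}\otimes L_1).$$
By Riemann–Roch, $\operatorname{ch}V_n$ is a polynomial in $n$. For $n\ge1$ we compute it from theta series. For $n=0$ we show that $V_0$ is supported exactly on $Z$.

Taking a constant term is Pixton's idea, and Riemann–Roch plays a related role in [JPPZ, CH]. Recovering the zero section from the cohomology of degree zero line bundles goes back to Mumford [Mum], and is used for degenerations in [BMP, BFIM]. We also use the description of toric vector bundles by Klyachko and Payne, and a variant of Demazure's computation of toric cohomology.

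## 2. Convex geometry

Fix a chart, and let $e_1,\dots,e_r$ be the generators of $C$. The value $\varphi(p)$ is the minimal expectation of $Q[K]/2$ over finitely supported $\mathbb Z^g$-valued random variables $K$ with mean $p$. So $\varphi(p)$, $\Phi_n(p)$ and $\nu$ are minima of linear functions of $x$, and are concave in $x$.

Put
$$\psi_0(x,y)=\inf_{k\in\mathbb Z^g}\big(\tfrac12Q[k]+k\cdot y\big),\qquad \psi_1(x,y)=\psi_0(x,y+z).$$
These concave functions are finite exactly on $\widetilde C=\{(x,y):y\in\operatorname{im}Q(x)\}$. The definition of $\Phi_n$ and Legendre duality give, on $\widetilde C$,
$$\begin{aligned}(n-1)\psi_0+\psi_1&=\min_p\big(\Phi_n(p)+p\cdot y\big),\\ \Phi_n(p)&=\max_{y\in \operatorname{im}Q}\big((n-1)\psi_0+\psi_1-p\cdot y\big).\end{aligned}\tag{3}$$
For $\mu\in\mathbb Z^g$, translating the lattice gives
$$\begin{aligned}\psi_0(x,y+Q\mu)&=\psi_0(x,y)-\mu\cdot y-\tfrac12Q[\mu],\\ \Phi_n(p+n\mu)&=\Phi_n(p)+\mu\cdot Qp+\tfrac n2Q[\mu]+z\cdot\mu.\end{aligned}\tag{4}$$
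Hence $\beta_n(m+n\mu)=\beta_n(m)$.

If we replace $z$ by $z+Q\mu$ and put $\ell=\frac12Q[\mu]+z\cdot\mu$, the new functions satisfy
$$\nu'=\nu-\ell,\qquad \Phi_n'(p-\mu)=\Phi_n(p)-\ell,\qquad \beta'_n(m-\mu)=\beta_n(m).\tag{5}$$

**Lemma 2.1.** *There is a coarsest finite rational polyhedral subdivision of $C$ on whose cones $\nu$ and all the $\Phi_2(p)$ are linear. It is compatible with passing to faces of $C$.*

*Proof.* The functions are concave. So it suffices to cover $C$ by finitely many rational polyhedral cones on which they are all linear. The common refinement of their domains of linearity is then the required subdivision.

The vectors $(\frac12Q_i[k]+z_i\cdot k)_i$, for $k\in\mathbb Z^g$, lie in $(\frac12\mathbb Z)^r$ and are bounded below. By Dickson's lemma only finitely many are minimal. So $\nu$ is a minimum of finitely many rational linear functions.

For $\Phi_2$, write $z_i=Q_iv_i$ with $v_i\in\mathbb Q^g$. For $(x,s)\in C\times\mathbb R_{\geq0}$ consider the semidefinite form
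$$\widehat Q[k,h]=\sum_i x_iQ_i[k+hv_i]+sh^2$$
on $\mathbb Z^{g+1}$, with convex envelope $\widehat\varphi$. By reduction theory, a rational polyhedral cone of semidefinite forms is covered by finitely many second Voronoi cones [AMRT, Ch. II; Nam]. On each of these, the envelope is linear in the form. Thus $C\times\mathbb R_{\ge0}$ is covered by finitely many rational polyhedral cones on which $\widehat\varphi$ is linear in $(x,s)$. Letting $s\to\infty$ shows that the projections of those cones which contain $(0,1)$ cover $C$.

Let $(x,s)$ lie in such a cone. Take a random variable with mean $(p/2,1/2)$ that is optimal for the parameter $(x,s+1)$. By linearity it is also optimal for the parameter $(0,1)$. Since $h^2\ge h$ on $\mathbb Z$, it is supported on $h\in\{0,1\}$. Conditioning on $h$ gives
$$\widehat\varphi\big(x,s+1;\,p/2,1/2\big)=\tfrac12\Phi_2(x;p)+\tfrac14\Big(\sum_i x_iQ_i[v_i]+s+1\Big).$$
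So $\Phi_2(p)$ is linear on the projection of the cone, for every $p$. ∎

Let $\Sigma_0$ consist of the cones $\{\psi_0=\frac12Q[k]+k\cdot y\}\subset\widetilde C$, for $k\in\mathbb Z^g$, and their faces. Define $\Sigma_1$ in the same way from $\psi_1$, and let $\Sigma$ be the common refinement. For a cone $c$, put $c_i=\{y:(e_i,y)\in c\}$. This is a possibly empty rational polytope, since the cones of $\Sigma_0$ cut out the Voronoi cells in $\operatorname{im}Q_i$.

**Lemma 2.2.** *Suppose that all the $\Phi_2(p)$ are linear on $C$.*

1. *Every cone $c$ of $\Sigma_0$, $\Sigma_1$ or $\Sigma$ is generated by the polytopes $\{e_i\}\times c_i$. In particular, these are rational polyhedral fans, and each cone of $\Sigma_0$ contains only finitely many cones of $\Sigma$.*
2. *All the $\varphi(p)$ and $\Phi_n(p)$ are linear on $C$.*
3. *If $z(x)=Q(x)\mu$ for some interior point $x\in C$ and some $\mu\in\mathbb Z^g$, then $z_i=Q_i\mu$ for all $i$.*

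*Proof.* Given $(x,y)\in\widetilde C$, choose $p$ minimizing $\Phi_2(x;p)+p\cdot y$. Subdifferentials of finite convex functions add, so
$$-y\in\partial\Phi_2(x;\cdot)(p)=\sum_{x_i>0}x_i\,\partial\Phi_2(e_i;\cdot)(p).$$
By (3), we can therefore write $(x,y)=\sum_{x_i>0}x_i(e_i,y_i)$ with
$$(\psi_0+\psi_1)(x,y)=\sum x_i(\psi_0+\psi_1)(e_i,y_i).$$
By concavity, the same equality holds for $\psi_0$ and $\psi_1$ separately. Thus a linear function that dominates $\psi_0$ or $\psi_1$, and agrees with it at $(x,y)$, also agrees with it at each $(e_i,y_i)$. This proves (1).

The same decomposition and (3) give $\Phi_n(x;p)\le\sum x_i\Phi_n(e_i;p)$. Concavity gives the reverse inequality. The argument also applies to $\varphi(p)=\max_y(\psi_0-p\cdot y)$. This proves (2).

For part (3), we may assume $\mu=0$ by equation (5). Then $\Phi_2(x;2p)=2\varphi(x;p)$ by convexity. For each $i$,
$$\Phi_2(e_i;2p)\le2\varphi(e_i;p)+z_i\cdot p.$$
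The sum of these inequalities with weights $x_i>0$ is an equality, so each is an equality. Choose $p$ near which $\varphi(e_i;\cdot)$ is affine. The choice $(a,b)=(p+\varepsilon z_i,p-\varepsilon z_i)$ lowers the value by $\varepsilon|z_i|^2$. Hence $z_i=0$. ∎

## 3. Charts and the class $\vartheta$

**Charts.** We use the standard description of semiabelian degenerations; see [FC, Ch. III], [Nam] and [EGS, §2]. Near a point of $S$ there is a symplectic basis of $H_1(A,\mathbb Z)$ whose first half is monodromy invariant. The period matrix of such a basis has the form (1). The uniformization extends to a surjective homomorphism
$$(\mathbb C^*)^g\times\Delta\to G|_\Delta\tag{6}$$
which is a local isomorphism.

To obtain (1) for $\zeta$, note that at the generic point of a boundary divisor, $G$ is the identity component of the Néron model. So some multiple $N\sigma$ extends outside codimension two. Lifting through (6), we find that $N\zeta-\tau\mu$ is holomorphic near a general point of $\{t_i=0\}$, for some $\mu\in\mathbb Z^g$. The monodromy of $\zeta$ is thus the real lattice vector $z_i=Q_i\mu/N$, which must lie in $\mathbb Z^g$. The function $\zeta_0$ extends over $\Delta$ by Hartogs' theorem.

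The forms $Q_i$ and $z_i$ descend to the lattice $H_1/H_1^{\rm inv}=\mathbb Z^g/\bigcap\ker Q_i$. There they are determined by the monodromy, the polarization and the lift $\zeta$. The functions $\varphi,\Phi_n,\beta_n$ descend as well. Together with (5), this shows that adaptedness and the power sums of the $\beta_n(m)$ are independent of the chart.

It also shows that the subdivisions of Lemma 2.1 glue. Any smooth refinement gives an adapted logarithmic modification.

**The class $\vartheta$.** A *frame* on a simply connected open subset of $U$ is a symplectic basis together with a lift $\zeta$. Changes of frame are composed of the following two types. Each carries the classical automorphy factors $\delta$ and $j$.

- **(T)** $\zeta'=\zeta+\tau\mu+\mu'$ with $\mu,\mu'\in\mathbb Z^g$. Here $\delta=1$ and $j=\mathbf e(-\tau[\mu]-2\mu\cdot\zeta)$.
- **(S)** $\tau'=(\gamma_1\tau+\gamma_2)R^{-1}$ and $\zeta'=(R^t)^{-1}\zeta$, where $\left(\begin{smallmatrix}\gamma_1&\gamma_2\\\gamma_3&\gamma_4\end{smallmatrix}\right)\in\mathrm{Sp}_{2g}(\mathbb Z)$ and $R=\gamma_3\tau+\gamma_4$. Here $\delta=\det R$ and $j=\mathbf e(\zeta^tR^{-1}\gamma_3\zeta)$.

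Functions of the frame transforming by $F'=\delta F$ are the sections of $\det\mathbb E$. In a chart, $F=1$ generates $\det\mathbb E$ over $\Delta$, by (6). Functions transforming by $F'=jF$ are the sections of a line bundle $\mathcal J$ on $U$. It is the pullback by $\sigma$ of the rigidified symmetric bundle of class $2\theta$.

Suppose $S$ is adapted. A vector $k$ attaining the minimum $\nu$ at an interior point of $C$ attains it everywhere, by linearity. By (5), we can therefore choose $\zeta$ so that $\nu=0$. We call such a chart *normalized*. Extend $\mathcal J$ over $S$ by declaring $F=1$ to be a generator in each normalized chart.

This is well defined if $j$ is a unit on $\Delta$ for changes between normalized charts at the same point.

- For (T), equation (5) gives $Q[\mu]+2z\cdot\mu=0$, so $j$ is a unit.
- For (S), the first halves of both bases are invariant, so $\gamma_3Q_i=0$. Thus $R$ is holomorphic on $\Delta$, and by symmetry so is $R^{-1}$. The symmetric matrix $R^{-1}\gamma_3$ kills every $z_i$. Hence $j=\mathbf e(\zeta_0^tR^{-1}\gamma_3\zeta_0)$ is a unit.

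The extended bundle is algebraic by GAGA. Over $U$ it has its usual algebraic structure, because the rational sections given by quotients of theta functions with characteristics are meromorphic along $D$. We put
$$\vartheta=\tfrac12c_1(\mathcal J).$$

**Functoriality.** Let $S$ be adapted and let $f:S'\to S$ be a morphism of pairs. A chart at $f(s')$ pulls back to a chart at $s'$. The data $(Q,z)$ pull back along a linear map $C'\to C$ which sends interior points to interior points. So $S'$ is adapted, and $\vartheta$ and $F_d(n)$ pull back.

By (6), $\sigma$ extends at the centre of a chart if and only if there is a $\mu\in\mathbb Z^g$ with $z_i=Q_i\mu$ for all $i$. By Lemma 2.2(3), this can be tested at one interior point of $C$. Therefore
$$S'^\circ=f^{-1}(S^\circ),\qquad Z'=f^{-1}(Z).$$
If $Z$ is closed, commutativity of Gysin maps gives $\mathrm{DR}(f^*\sigma)=f^*\mathrm{DR}(\sigma)$.

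It remains to prove that $Z$ is closed, and Theorem 1(b). Both can be checked after a generically finite surjective $f$, since $f$ is proper and $f_*f^*$ is multiplication by $\deg f$.

## 4. A proper model

From now on $S$ is adapted and charts are normalized. After a generically finite cover we may assume the following.

- $S$ is a projective variety and $D$ has simple normal crossings.
- $A$ has a symmetric theta divisor $\Theta$.
- All entries of the $Q_i$ are even, and every ray of $\Sigma$ is generated by a vector $(e_i,y)$ with $y\in\mathbb Z^g$.

For the last condition, there are finitely many vertices over $e_i$ modulo $Q_i\mathbb Z^g$. A Kawamata cover [Laz, §4.1] with sufficiently divisible ramification clears their denominators.

Let
$$\theta(w,\tau)=\sum_{k\in\mathbb Z^g}\mathbf e\big(\tfrac12\tau[k]+k\cdot w\big)$$
be Riemann's theta function. For each frame, we place the origin of the coordinate $w$ on $A$ at the unique 2-torsion point for which $\Theta=\{\theta(w,\tau)=0\}$. Translation by $\sigma$ is still $w\mapsto w+\zeta$. Put $u=\mathbf e(w)\in(\mathbb C^*)^g$.

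In a chart, let $\widetilde Y_0,\widetilde Y_1,\widetilde X$ be the toric varieties of $\Sigma_0,\Sigma_1,\Sigma$, pulled back along $(t_1,\dots,t_r):\Delta\to\mathbb C^r$. For a linear function $a$ on $C$, write $t^a=\prod t_i^{a(e_i)}$. For an integral piecewise linear function $\psi$, let $\mathcal O(\psi)$ be the line bundle generated by $t^au^k$ over each cone on which $\psi=a(x)+k\cdot y$.

Linearity of $\varphi$ means that $Q(C)$ lies in one second Voronoi cone. We can therefore use the Delaunay–Voronoi family of Namikawa, Alexeev–Nakamura and Alexeev [Nam; AN; Ale, §5]. An analytic exposition is in [EGS, §§3, 6]. We use it in the following form.

**Theorem 4.1** (known). *The pair $(A,\Theta)$ extends to a flat projective family $Y\to S$ with a relatively ample Cartier divisor $\overline\Theta$ and an action of $G$ extending translation. In a small chart, $Y|_\Delta=\widetilde Y_0/\mathbb Z^g$. Here $\mu\in\mathbb Z^g$ acts by $u\mapsto\mathbf e(\tau\mu)u$, and this action is free and properly discontinuous. The divisor $\overline\Theta$ is the zero locus of $\theta(w,\tau)$ as a section of $\mathcal O(\psi_0)$.*

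Let $X$ be the normalization of the closure in $Y\times_SY$ of the graph of translation by $\sigma$. Let $\pi:X\to S$ be the projection, and let $L_0,L_1$ be the two pullbacks of $L=\mathcal O(\overline\Theta)$. They are $\pi$-nef and $\pi$-big. For $n\in\mathbb Z$ put $V_n=R\pi_*(L_0^{n-1}\otimes L_1)$.

**Lemma 4.2.** *We have $X|_\Delta=\widetilde X/\mathbb Z^g$. The map $\pi$ is flat, $X$ has Gorenstein rational singularities, and $K_X$ is trivial on the fibres of $\pi$.*

*Proof.* The map $\widetilde X\to\widetilde Y_0$ is proper by Lemma 2.2(1). The map $\widetilde X\to\widetilde Y_0\times_\Delta\widetilde Y_1$ is finite, because $\Sigma$ is the common refinement. Multiplication by $\mathbf e(\zeta)$ identifies $\widetilde Y_1$ with $\widetilde Y_0$. So $\widetilde X/\mathbb Z^g$ maps properly to $(Y\times_SY)|_\Delta$ with discrete fibres, and it maps isomorphically onto the graph over $U$. It is normal, so it equals $X|_\Delta$.

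Toric varieties are Cohen–Macaulay and have rational singularities. Each cone of $\Sigma$ maps onto a face of $C$, so the fibres of $\pi$ have dimension $g$. Hence $\pi$ is flat.

The form $dt\wedge du_1/u_1\wedge\dots\wedge du_g/u_g$, where $dt$ is the volume form of $\Delta$, is $\mathbb Z^g$-invariant. It has order zero along the divisor of each ray $(e_i,y)$, so it generates the canonical sheaf. ∎

For every $n\in\mathbb Z$, sections of $L_0^{n-1}\otimes L_1$ thus correspond to sections $F$ of $\mathcal O((n-1)\psi_0+\psi_1)$ on $\widetilde X$ that satisfy
$$F(w+\tau\mu)=\mathbf e\big(-\tfrac n2\tau[\mu]-n\mu\cdot w-\mu\cdot\zeta\big)F(w).\tag{7}$$

## 5. Positive $n$

Fix $n\ge1$. For a frame and $m\in(\mathbb Z/n)^g$ put
$$\theta_{n,m}=\sum_{k\equiv m\ (n)}\mathbf e\Big(\frac{\tau[k]}{2n}+\frac{k\cdot\zeta}n+k\cdot w\Big),\qquad f_m=\frac{\theta_{n,m}}{\theta(w,\tau)^{n-1}\,\theta(w+\zeta,\tau)} .$$
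Comparing Fourier coefficients shows that the $\theta_{n,m}$ form a basis of the solutions of (7) over $U$. So the meromorphic functions $f_m$ on $A$ form a local basis of $V_n|_U$.

**Lemma 5.1.** *$V_n$ is a vector bundle. In a normalized chart it has the basis $t^{\beta_n(m)/n}f_m$.*

*Proof.* The variety $X$ has canonical singularities, and $L_0^{n-1}\otimes L_1\otimes K_X^{-1}$ is $\pi$-nef and $\pi$-big. The higher direct images therefore vanish, by the relative Kawamata–Viehweg theorem [KMM, §1-2].

Since $\nu=0$ and $\beta_n$ is periodic,
$$t^{\beta_n(m)/n}\theta_{n,m}=\sum_{k\equiv m}\varepsilon_k(t)\,t^{\Phi_n(k)}u^k,\tag{8}$$
where the $\varepsilon_k$ are units on $\Delta$.

Consider a holomorphic function on the part of $\widetilde X$ over $U$. By normality, it extends to a section of $\mathcal O((n-1)\psi_0+\psi_1)$ if and only if it has the required order along the divisor of each ray $(e_i,y)$. Along that divisor, $t$ and $ut_i^{-y}$ are coordinates. So the condition can be checked on each Laurent term $h(t)u^k$ separately, and it reads
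$$\operatorname{ord}_{t_i}h\ \ge\ \big((n-1)\psi_0+\psi_1\big)(e_i,y)-k\cdot y.$$
By (3), the maximum of the right side over the vertices $y$ is $\Phi_n(e_i;k)$. In particular this number is an integer. Comparing with (8), a linear combination of the series (8) extends exactly when all its coefficients are holomorphic across $D$. ∎

The next lemma is a form of the theory of toric vector bundles [Kly, Pay].

**Lemma 5.2.** *Let $S$ be a smooth projective variety with a simple normal crossings divisor $D=\sum_{i\in I}D_i$, and let $W$ be a finite-dimensional vector space. Let $V\subset W\otimes\mathcal O_S(*D)$ be an analytic subsheaf. Suppose that near each point $V$ has a basis $t^{b_m}v_m$, where $(v_m)$ is a basis of $W$ and the $b_m$ are integral linear functions, all depending on the point. Then $\operatorname{ch}V$ is the class of $\sum_m\exp(-b_m)$.*

*Proof.* Put $W_i^a=\langle v_m:b_m(e_i)\le a\rangle$. This is the space of $v\in W$ such that $t_i^av$ lies in $V$ at nearby general points of $D_i$. It is locally constant along $D_i$, hence constant.

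Let $T=\mathbb G_m^I$. Let $\Omega\subset\mathbb A^I$, with coordinates $\xi_i$, be the union of the open sets $\Omega_J=\{\xi_i\ne0\text{ for }i\notin J\}$ over those $J$ with $\bigcap_{i\in J}D_i\neq\emptyset$. The modules
$$\bigoplus_{a\in\mathbb Z^I}\xi^a\bigcap_{i\in J}W_i^{a_i}$$
glue to a $T$-equivariant sheaf on $\Omega$. On $\Omega_J$ it is free with basis $\xi^{b_m}v_m$, where the data are taken at a point of $\bigcap_J D_i$.

The divisors $D_i$ define a map $S\to[\Omega/T]$, and the pullback of this bundle is $V$. The ring $\mathrm{CH}_T^*(\Omega)$ is the Stanley–Reisner ring, which injects into $\prod_J\mathrm{CH}^*_T(\Omega_J)$. On $\Omega_J$ the bundle splits with Chern roots $-b_m$. ∎

**Proposition 5.3.** *For $n\ge1$,*
$$\operatorname{ch}V_n=\exp\Big(\frac{n-1}2\lambda_1+\vartheta\Big)\sum_{m\in(\mathbb Z/n)^g}\exp\Big(-\frac{\vartheta+\beta_n(m)}n\Big).$$

*Proof.* We claim that under any change of frame the vector $f=(f_m)$ transforms as
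$$f'=\delta^{-(n-1)/2}\,j^{-(n-1)/2n}\,\rho f,\tag{9}$$
where $\rho$ lies in a fixed finite group of constant matrices. The factors $\delta$ and $j$ are cocycles, so it suffices to treat generators. The matrices below are given up to $8n$-th roots of unity.

- For (T), completing the square gives $(\rho f)_m=\mathbf e(m\cdot\mu'/n)f_{m+\mu}$.
- Elements of $\mathrm{GL}_g(\mathbb Z)$ permute the $f_m$ through their action on $(\mathbb Z/n)^g$.
- For $\tau'=\tau+b$ we have $w'=w+\frac12\operatorname{diag}b$, and $(\rho f)_m=\mathbf e\big(b[m]/2n+\frac12m\cdot\operatorname{diag}b\big)f_m$.
- For $(\tau',\zeta',w')=(-\tau^{-1},\tau^{-1}\zeta,\tau^{-1}w)$, Poisson summation gives
$$\theta'_{n,m}=\det(\tau/i)^{1/2}\,\mathbf e\Big(\frac{\tau^{-1}[nw+\zeta]}{2n}\Big)\,n^{-g/2}\sum_{l}\mathbf e(-m\cdot l/n)\,\theta_{n,l}.$$
Apply the case $n=1$ of this formula to each factor of the denominator of $f_m$, and use
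$$\tfrac1n\tau^{-1}[nw+\zeta]-(n-1)\tau^{-1}[w]-\tau^{-1}[w+\zeta]=-\tfrac{n-1}n\tau^{-1}[\zeta].$$
This gives (9), with $\rho$ the finite Fourier transform.

These finitely many matrices have finite order. They normalize the finite Heisenberg group generated by the matrices of type (T) and the $8n$-th roots of unity. That group acts irreducibly. By Schur's lemma, the group generated by all the $\rho$ is finite modulo scalars. Its determinants form a finite group, so it is finite. This proves the claim.

We may check the proposition after pulling $V_n$ back to a further generically finite cover. By the Bloch–Gieseker construction [Laz, §4.1], we may assume that there is a line bundle $N$ with
$$N^{2n}\cong(\det\mathbb E)^{n(n-1)}\otimes\mathcal J^{n-1}.$$
A frame determines a local generator $\eta$ of $N$, up to a $2n$-th root of unity. It transforms by the scalar factor in (9). In a normalized chart it generates $N$ over the whole polydisc.

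By (9), the sections $v_m=f_m\otimes\eta^{-1}$ span a local system with finite monodromy in $(V_n\otimes N^{-1})|_U$. After another cover this local system is constant. By Lemma 5.1, the bundle $V_n\otimes N^{-1}$ has local bases $t^{\beta_n(m)/n}v_m$. The exponents are now integers, since the $v_m$ are single-valued.

Apply Lemma 5.2, and use $c_1(N)=\frac{n-1}2\lambda_1+(1-\frac1n)\vartheta$. ∎

## 6. The case $n=0$

Put $P=L_0^{-1}\otimes L_1$.

**Proposition 6.1.** *For $s\in S$, we have $H^*(X_s,P)\neq0$ if and only if $s\in Z$.*

The proof uses only a chart at $s$. It therefore also applies when $\sigma$ is a local holomorphic section of $G$.

*Proof.* The pullback of $P$ to $\widetilde X$ is $\mathcal O(\psi)$, where $\psi=\psi_1-\psi_0$. By (7), $\mu\in\mathbb Z^g$ acts on it by
$$F(w)\mapsto\mathbf e(\mu\cdot\zeta)F(w+\tau\mu).\tag{10}$$
This action commutes with that of the compact torus $(S^1)^g$ on the variable $u$.

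*Step 1: decomposition into weights.* Put $\mathbf 1=\sum e_i$. In this proof $Q$ and $z$ are evaluated at $\mathbf 1$, and $E=\operatorname{im}Q$.

Consider the cones $c\in\Sigma$ that map onto $C$. By Lemma 2.2(1), their slices over $\mathbf 1$ are the Minkowski sums $\bar c=\sum_ic_i$. These slices form a locally finite decomposition of $E$ into polytopes. The corresponding affine toric charts give a $\mathbb Z^g$-invariant Stein cover $\{U_c\}$ of $\widetilde X_s$. Intersections of the $U_c$ correspond to intersections of the cells $\bar c$.

Let $\check C^\bullet$ be the Čech complex of $\mathcal O(\psi)|_{\widetilde X_s}$ for this cover. The double complex of group cochains of $\mathbb Z^g$ with values in $\check C^\bullet$ computes $H^*(X_s,P)$. It consists of Fréchet spaces with a continuous $(S^1)^g$-action. Its cohomology is finite-dimensional, hence Hausdorff, and is the sum of its weight spaces. Averaging against a character commutes with the differentials. So for each weight $m\in\mathbb Z^g$ there is a spectral sequence
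$$H^p\big(\mathbb Z^g,H^q(\check C^\bullet_m)\big)\Longrightarrow H^{p+q}(X_s,P)_m.\tag{11}$$

*Step 2: the complex of weight $m$.* The monomial $t^au^m$ is a section of $\mathcal O(\psi)$ over the cone $c$ if and only if, for all $i$,
$$a_i\ge a_i(c):=\max_{y\in c_i}\big(\psi(e_i,y)-m\cdot y\big).$$
On the fibre $U_c$, the weight $m$ part is therefore one-dimensional, spanned by $t^{a(c)}u^m$.

For a face $c'$ of $c$ that also maps onto $C$, we have $a_i(c')\le a_i(c)$. Restriction sends generator to generator if equality holds for all $i$, and is zero otherwise. Define
$$h(y)=\psi(\mathbf 1,y)-m\cdot y\qquad(y\in E).$$
Then $\sum_ia_i(c)=\max_{\bar c}h$, and this is an integer. So restriction is nonzero exactly when $\max_{\bar c'}h=\max_{\bar c}h$.

Let $\mathcal N_a$ be the nerve of the cover of $\{h\ge a\}$ by the convex polytopes $\bar c\cap\{h\geq a\}$. We have shown that
$$\check C_m^\bullet=\prod_{a\in\mathbb Z}C^\bullet(\mathcal N_a,\mathcal N_{a+1};\mathbb C).\tag{12}$$
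By the nerve theorem, $\mathcal N_a$ is homotopy equivalent to $\{h\ge a\}$.

*Step 3: the superlevel sets.* Put $v=z+Qm\in E$. By (4),
$$h(y)=\psi_0(\mathbf 1,y+v)-\psi_0(\mathbf 1,y)+\text{constant}.$$

Suppose $v\ne0$. Since $\psi_0$ is concave, $h$ is nondecreasing in the direction $-v$. Let $\langle\,,\rangle$ be the inner product on $E$ with $\langle Qa,Qb\rangle=a\cdot Qb$. By (4), the function $\psi_0(\mathbf 1,y)+\frac12\langle y,y\rangle$ is periodic. Hence $h(y)+\langle v,y\rangle$ is bounded.

It follows that each set $\{h\ge a\}$ is stable under translation by $-\mathbb R_{\ge0}v$ and contains a half-space $\{\langle v,y\rangle\le-M\}$. Every compact subset of $\{h\ge a\}$ can be slid into this half-space without leaving $\{h\geq a\}$. So all the superlevel sets are nonempty and acyclic. By (12) and (11), $H^*(X_s,P)_m=0$.

Suppose $v=0$. Then $h$ is constant, so the cohomology of (12) is $\mathbb C$, in degree $0$. It is spanned by a monomial $t^au^m$. By Lemma 2.2(3), $z_i+Q_im=0$ for all $i$. Thus $\chi=\mathbf e(\zeta+\tau m)$ is a holomorphic map $\Delta\to(\mathbb C^*)^g$, and it lifts $\sigma$.

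By (10), $\mu$ acts on $t^au^m$ through the character $\chi(s)^\mu$. The cohomology of $\mathbb Z^g$ with values in a character is nonzero exactly when the character is trivial. So $H^*(X_s,P)_m\ne0$ if and only if $\chi(s)=1$.

We conclude that $H^*(X_s,P)\ne0$ if and only if $\sigma$ has a holomorphic lift through (6) with value $1$ at $s$. Since (6) is a local isomorphism, this is equivalent to $s\in Z$. ∎

**Proposition 6.2.** *The locus $Z$ is closed in $S$, and*
$$\operatorname{ch}V_0=(-1)^g\,\mathrm{DR}(\sigma)+(\text{terms of codimension}>g).$$

*Proof.* Since $\pi$ is flat and projective, $V_0$ is a perfect complex with derived fibres $R\Gamma(X_s,P)$. By Proposition 6.1 its support is $Z$. In particular $Z$ is closed.

Let $\alpha:G\times_SY\to Y$ be the action, and put
$$\mathcal K=R\,\mathrm{pr}_{G*}\big(\alpha^*L\otimes\mathrm{pr}_Y^*L^{-1}\big).$$
This is a perfect complex on $G$. Proposition 6.1, applied to local sections through arbitrary points of $G$, shows that its support is $0_G$.

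Consider its localized Chern character in $\mathrm{CH}_*(0_G)$ [Ful, Ch. 18]. The top-dimensional part is a multiple of $[0_G]$. The coefficient is the alternating sum of the lengths of the cohomology sheaves of $\mathcal K$ at the generic point of $0_G$.

Over the generic point of $S$, the complex $\mathcal K$ is the derived pushforward of the Poincaré bundle, up to a line bundle. By [Mum, §13], this is a skyscraper sheaf of length one in degree $g$. So the coefficient is $(-1)^g$.

Over $S^\circ$, translation by $\sigma$ is an automorphism of $Y$. There $X=Y$, and $V_0=L\sigma^*\mathcal K$ by base change. Localized Chern characters commute with restriction to open subsets and with $\sigma^!$. Hence the localized Chern character of $V_0$ on $Z$ is $(-1)^g\sigma^![0_G]$ plus terms of lower dimension. Pushing forward to $S$ gives the result. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* Part (a) follows from §3 and Proposition 6.2.

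For (b), let $X'\to X$ be a resolution, with projection $\pi':X'\to S$. Since $X$ has rational singularities, Grothendieck–Riemann–Roch gives, for all $n\in\mathbb Z$,
$$\operatorname{ch}V_n=\pi'_*\Big(\exp\big((n-1)c_1(L_0)+c_1(L_1)\big)\operatorname{td}(T_{X'}-\pi'^*T_S)\Big).$$
So the codimension $d$ part $\Pi_d(n)$ of
$$\exp\big(-\tfrac{n-1}2\lambda_1-\vartheta\big)\operatorname{ch}V_n$$
is a polynomial in $n$ of degree at most $g+d$.

By Proposition 5.3, $\Pi_d(n)=(-1)^dn^{g-d}F_d(n)$ for $n\ge1$. By Proposition 6.2, $\Pi_d(0)=0$ for $d<g$, and $\Pi_g(0)=(-1)^g\mathrm{DR}(\sigma)$. Formula (2) is the vanishing of the $(2g+1)$-st finite difference of $\Pi_g$. ∎

*Proof of Corollary 2.* Take $G$ to be the universal semiabelian scheme and $\sigma=0$. The $Q_i$ are the generators of the cones of the given fan. We have $z=0$, $\nu=0$, $\vartheta=0$ and $\Phi_n(p)=n\varphi(p/n)$. The function $\varphi(p)$ is linear on second Voronoi cones, so the compactification is adapted. The self-intersection formula gives $\mathrm{DR}(0)=(-1)^g\lambda_g$. Now apply (2). ∎

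*Proof of Corollary 3.* Let $G$ be the pullback of the universal semiabelian scheme to $\overline{\mathcal X}_g$, and let $\sigma$ be the tautological section over $\mathcal X_g$. Choose an adapted logarithmic modification $p:S\to\overline{\mathcal X}_g$.

The stack $S$ is again a toroidal compactification of $\mathcal X_g$. So in a chart the forms $d\tau_{ab}$ ($a\le b$) and $d\zeta_a$ are a basis of $\Omega^1_S(\log D)$. Near a point of $Z$, we can choose $\zeta$ holomorphic with $Z=\{\zeta=0\}$. Therefore $Z$ is smooth of codimension $g$ and transverse to the boundary strata. It is thus the closure of the zero section, and $\mathrm{DR}(\sigma)=[Z]$.

The difference $\vartheta-p^*\bar\theta$ is a combination of boundary divisors. By (2), $[Z]$ is a polynomial in $p^*\bar\theta$ with piecewise polynomial coefficients. Pushforward along logarithmic modifications preserves piecewise polynomial classes [MPS], so the projection formula finishes the proof. ∎

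## 8. Comparison with known formulas

**Torus rank one.** Here the data descend to a lattice of rank one. Write $Q[k]=\ell k^2$, and choose the sign and the lift so that $0\le z\le\ell/2$. For $0\le m<n$ one finds $\Phi_n(m)=\ell m/2$, so
$$\beta_n(m)=\tfrac12\ell m(n-m)-zm.$$
The constant term of $\frac1n\sum_{m=0}^{n-1}m^j$ is the Bernoulli number $B_j$. Over the locus of torus rank at most one, Theorem 1 therefore reads
$$\mathrm{DR}(\sigma)=\frac1{g!}\big(\vartheta-\tfrac12\ell B^2-zB\big)^g,\qquad B^j:=B_j .$$
This is [BFIM, Theorem A], whose theta class is $\vartheta+z/2$. For $\sigma=0$ it gives $\lambda_g=B_{2g}\ell^g/(2^gg!)$, the formula of [EG].

**Jacobians with $\sigma=0$.** Here the lattice is $H_1(\Gamma,\mathbb Z)$ for the dual graph $\Gamma$, and $Q[k]=\sum_e\ell_ek_e^2$. Every real flow is a convex combination of integer flows obtained by rounding its entries. Hence
$$\beta_n(m)=\sum_e\tfrac12\ell_e\,w_e(n-w_e),\qquad w_e\equiv m_e \pmod n,\quad 0\le w_e<n.$$
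Theorem 1 becomes Pixton's formula for $(-1)^g\lambda_g$ [JPPZ].

## References

- [A+] K. Amini, Y.-C. Chou, L. Herr, D. Holmes, I. Huq-Kuruvilla, Y.-P. Lee, *On the K-theoretic logarithmic double ramification class*, arXiv:2607.13376.
- [Ale] V. Alexeev, *Complete moduli in the presence of semiabelian group action*, Ann. of Math. 155 (2002).
- [AMRT] A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, *Smooth compactifications of locally symmetric varieties*, 2nd ed., Cambridge, 2010.
- [AN] V. Alexeev, I. Nakamura, *On Mumford's construction of degenerating abelian varieties*, Tohoku Math. J. 51 (1999).
- [BFIM] Y. Bae, J. Feusi, A. Iribar López, S. Molcho, *Weight decomposition for toroidal abelian fibrations*, arXiv:2608.14337.
- [BHPSS] Y. Bae, D. Holmes, R. Pandharipande, J. Schmitt, R. Schwarz, *Pixton's formula and Abel–Jacobi theory on the Picard stack*, Acta Math. 230 (2023).
- [BMP] Y. Bae, S. Molcho, A. Pixton, *Fourier transforms and Abel–Jacobi theory*, arXiv:2506.06116.
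- [CH] A. Chiodo, D. Holmes, *Double ramification cycles within degeneracy loci via moduli of roots*, preprint, 2024.
- [CJ] E. Clader, F. Janda, *Pixton's double ramification cycle relations*, Geom. Topol. 22 (2018).
- [CMOP] S. Canning, S. Molcho, D. Oprea, R. Pandharipande, *Tautological projection for cycles on the moduli space of abelian varieties*, arXiv:2401.15768.
- [DM] C. Deninger, J. Murre, *Motivic decomposition of abelian schemes and the Fourier transform*, J. reine angew. Math. 422 (1991).
- [EG] T. Ekedahl, G. van der Geer, *Cycles representing the top Chern class of the Hodge bundle on the moduli space of abelian varieties*, Duke Math. J. 129 (2005).
- [EGS] P. Engel, O. de Gaay Fortman, S. Schreieder, *Combinatorics and Hodge theory of degenerations of abelian varieties: a survey of the Mumford construction*, arXiv:2507.15695.
- [FC] G. Faltings, C.-L. Chai, *Degeneration of abelian varieties*, Springer, 1990.
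- [Ful] W. Fulton, *Intersection theory*, 2nd ed., Springer, 1998.
- [GZ] S. Grushevsky, D. Zakharov, *The zero section of the universal semiabelian variety and the double ramification cycle*, Duke Math. J. 163 (2014).
- [H] D. Holmes, *Extending the double ramification cycle by resolving the Abel–Jacobi map*, J. Inst. Math. Jussieu 20 (2021).
- [HMPPS] D. Holmes, S. Molcho, R. Pandharipande, A. Pixton, J. Schmitt, *Logarithmic double ramification cycles*, Invent. Math. 240 (2025).
- [HS] D. Holmes, R. Schwarz, *Logarithmic intersections of double ramification cycles*, Algebr. Geom. 9 (2022).
- [JPPZ] F. Janda, R. Pandharipande, A. Pixton, D. Zvonkine, *Double ramification cycles on the moduli spaces of curves*, Publ. Math. IHÉS 125 (2017).
- [Kly] A. Klyachko, *Equivariant bundles on toral varieties*, Math. USSR Izv. 35 (1990).
- [KMM] Y. Kawamata, K. Matsuda, K. Matsuki, *Introduction to the minimal model problem*, Adv. Stud. Pure Math. 10 (1987).
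- [Laz] R. Lazarsfeld, *Positivity in algebraic geometry I*, Springer, 2004.
- [MPS] S. Molcho, R. Pandharipande, J. Schmitt, *The Hodge bundle, the universal 0-section, and the log Chow ring of the moduli space of curves*, Compos. Math. 159 (2023).
- [Mum] D. Mumford, *Abelian varieties*, Oxford, 1970.
- [Nam] Y. Namikawa, *A new compactification of the Siegel space and degeneration of abelian varieties I, II*, Math. Ann. 221 (1976).
- [Pay] S. Payne, *Moduli of toric vector bundles*, Compos. Math. 144 (2008).
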